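\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ad}{{\mathbf A}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Reg}{{\mathbf{Reg}}}
\newcommand{\et}{{\operatorname{et}}}
\newcommand{\ho}{{\operatorname{hom}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Homotopy-invariant obstructions]{Insufficiency of homotopy-invariant cohomological obstructions to rational points}
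\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every global field we construct a smooth projective $3$-fold without rational points that has an adelic point surviving every obstruction defined by an $\Aff^1$-invariant cohomology theory with Galois descent or with transfers, even on finite \'etale covers. The least degree of a closed point can be made arbitrarily large. Over a number field these obstructions are strictly stronger than the \'etale Brauer-Manin obstruction: they account for Poonen's $3$-fold, and they decide the existence of rational points on all curves and on all surfaces that are not geometrically rational.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $k$ be a global field with ad\`ele ring $\Ad$. As in \cite{Poo10}, \defi{nice} means smooth, projective, and geometrically integral. Skorobogatov \cite{Sko99} showed that the Brauer-Manin obstruction becomes stronger when applied to finite \'etale covers. Poonen \cite{Poo10} then found, in characteristic not $2$, a nice $3$-fold $X$ with $X(k)=\emptyset$ whose \'etale Brauer set $X(\Ad)^{\et,\Br}$ is nonempty. There are now examples in characteristic $2$ \cite{Vir12}, examples of dimension $2$ \cite{HS14,CTPS16}, examples with trivial Albanese variety \cite{Sme17}, and a simply connected example over a global function field \cite{KPS22}.

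In these works the variety changes and the obstruction does not. Over number fields, the descent obstruction \cite{Dem09,Sko09}, the \'etale homotopy obstruction \cite{HS13}, and the iterated descent obstruction \cite{Cao20} all turned out to be equivalent to the \'etale Brauer-Manin obstruction.

Yet Poonen's example does have a cohomological explanation. It is fibered over a curve of positive genus, and each fiber above a rational point has a Brauer-Manin obstruction. As we shall see, this explanation comes from an \'etale cohomology theory that does not distinguish $U$ from $U\times\Aff^1$, and theories of the same kind account for the surfaces of \cite{HS14,CTPS16}. One may therefore ask whether all such theories together suffice.

\subsection{Our result}

They do not. Each contravariant functor $F$ on $k$-schemes cuts out a set $X(\Ad)^F$ containing $X(k)$. Let $X(\Ad)^\ho$ be the intersection of these sets over all homotopy-invariant $F$ that either satisfy Galois descent or have transfers; the axioms are in Section~\ref{S:obstructions}. The first class contains $\pi_0$ of every $\Aff^1$-invariant \'etale sheaf of spaces, with no finiteness or commutativity assumption. The second contains the Brauer group, algebraic $K$-theory, and motivic cohomology. Applying all these obstructions to finite \'etale covers gives a set with
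\[
 X(k)\subseteq X(\Ad)^{\et,\ho}\subseteq X(\Ad)^{\ho}\cap X(\Ad)^{\et,\Br}.
\]

\begin{theorem}\label{T:main}
Let $k$ be a global field and let $d\ge1$. There is a nice $3$-fold $X$ over $k$ that has no closed point of degree at most $d$ and satisfies $X(\Ad)^{\et,\ho}\ne\emptyset$.
\end{theorem}

The next result measures how much stronger than the \'etale Brauer-Manin obstruction this is.

\begin{theorem}\label{T:strength}
Let $X$ be a nice variety over a number field $k$.
\begin{enumerate}
\item[(a)] Let $\beta\colon X\to B$ be a morphism to a projective $k$-variety such that $B_{\kbar}$ contains no rational curve. Then
\[
 X(\Ad)^\ho\subseteq\bigcup_{b\in B(k)}X_b(\Ad)^{\et,\Br}.
\]
In particular, $X(\Ad)^\ho\subseteq X(\Ad)^{\et,\Br}$.
\item[(b)] Suppose that $X$ is a curve, or a surface that is not geometrically rational. If $X(\Ad)^\ho\ne\emptyset$, then $X(k)\ne\emptyset$.
\end{enumerate}
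\end{theorem}

The $3$-fold of Theorem~\ref{T:main} is a smooth projective model of
\[
 f(x_1)f(x_2)f(x_3)=\gamma(c).
\]
Here $c$ ranges over a curve $C$ with a $k$-point, and $\gamma$ is a function vanishing at every point of $C$ of degree at most $d$. The polynomial $f$ has a root in each completion of $k$ but none in an extension of degree at most $d$. Above a $k$-point of $C$ lies a union of affine planes, which a homotopy-invariant theory cannot tell from its nerve. The Galois group acts on this nerve without a fixed point, but for suitable $f$ it has a \emph{homotopy} fixed point. For a theory with Galois descent, this serves as a rational point.

\subsection{Commentary}

Theorem~\ref{T:main} is sharp in two respects. It becomes false if either homotopy invariance or Galois descent is deleted from the axioms (Remark~\ref{R:sharp}). And by Theorem~\ref{T:strength}, the dimension cannot be lowered over a number field, unless the Brauer-Manin obstruction is insufficient for some geometrically rational surface, contrary to a conjecture of Colliot-Th\'el\`ene and Sansuc.

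We do not obtain a simply connected example. Over number fields such examples follow from conjectures of Lang \cite{SW95,Poo01} or from the $abc$ conjecture \cite{Sme17}. (A proof of Vojta's conjecture has been announced; see \cite[\S1.4]{Tur26}. Nothing here depends on it.) Nor does Theorem~\ref{T:main} concern obstructions computed on Zariski open covers, for which see \cite{CS20}.

Several ideas are borrowed. Fibering over a curve with few points is Poonen's method. Harpaz and Skorobogatov \cite{HS14} introduced singular fibers built from a finite scheme violating the Hasse principle, and our treatment of transfers is a variant of their Brauer group argument. Homotopy fixed points are used to study rational points in \cite{HS13}. That groups not of prime power order can have homotopy fixed points without fixed points goes back to \cite{CF59,Jac88}. The proof of Theorem~\ref{T:strength}(b) is related to the study of $\Aff^1$-connected components of non-uniruled surfaces in \cite{BHS15}.

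\subsection{Outline of the paper}

After fixing notation, we define the obstructions in Section~\ref{S:obstructions} and prove Theorem~\ref{T:strength}(a). Part (b) is proved in Section~\ref{S:surfaces}. Section~\ref{S:planes} studies the union of planes, and Section~\ref{S:pencil} places it in a pencil. The $3$-fold is built in Section~\ref{S:construction}, and the proof of Theorem~\ref{T:main} ends in Section~\ref{S:no obstruction}. The one lemma we need from homotopy theory is proved in an appendix.

\section{Notation}

We write $\kbar$ for a separable closure of $k$ and $k_v$ for the completion at a place $v$. For a projective $k$-scheme $V$ we have $V(\Ad)=\prod_vV(k_v)$. We let $\Br V$ be the torsion subgroup of $H^2_{\et}(V,\mathbb G_m)$, which is the whole group if $V$ is regular. Let $\Reg$ be the category of separated regular noetherian $k$-schemes. We abbreviate $F(\Spec L)$ to $F(L)$.

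\defi{Spaces} are objects of the $\infty$-category of spaces \cite{Lur09}, so limits and colimits of spaces are homotopy limits and colimits. Sets, groupoids, and $2$-groupoids are regarded as spaces. If a finite group $G$ acts on a space $T$, then $T^{hG}$ is the space of homotopy fixed points. For $G$-spaces $S$ and $T$, the space of maps of $G$-spaces from $S$ to $T$ is $\Map(S,T)^{hG}$.

\section{Homotopy-invariant obstructions to rational points}\label{S:obstructions}

Let $X$ be a smooth projective scheme over a global field $k$.

\subsection{The obstruction attached to a functor}
(See \cite[\S8.1]{Poo17}.) Let $F$ be a contravariant functor from $\Reg$ to sets. A point $(x_v)\in X(\Ad)$ belongs to $X(\Ad)^F$ if for each $A\in F(X)$ there is an $a\in F(k)$ whose image in $F(k_v)$ is $x_v^*A$ for every $v$. Clearly $X(k)\subseteq X(\Ad)^F$. For $F=\Br$ this is the Brauer-Manin set, by class field theory.

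\subsection{Functors with descent}
Call $F$ a \defi{descent functor} if $F=\pi_0\calF$ for a contravariant functor $\calF$ from $\Reg$ to spaces such that
\begin{enumerate}
\item[(D1)] $\calF$ takes finite disjoint unions to products;
\item[(D2)] $\calF(U)\to\calF(U\times\Aff^1)$ is an equivalence for all $U$;
\item[(D3)] $\calF(U)\to\calF(U_L)^{h\Gal(L/k)}$ is an equivalence for all $U$ and all finite Galois extensions $L/k$.
\end{enumerate}
Every \'etale sheaf of spaces satisfies (D1) and (D3). In characteristic $0$, examples of descent functors are $H^1(-,G)$ for a finite \'etale group scheme $G$, and $H^i(-,M)$ for a finite Galois module $M$.

\subsection{Functors with transfers}
Call a contravariant functor $F$ from $\Reg$ to abelian groups a \defi{transfer functor} if
\begin{enumerate}
\item[(T1)] $F$ takes finite disjoint unions to products;
\item[(T2)] for each finite separable $L/k$, all points of $\PP^1(L)$ induce the same map $F(\PP^1_L)\to F(L)$;
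\item[(T3)] for finite \'etale $k$-schemes $E$ and $E'$ there is a homomorphism $\operatorname{tr}\colon F(E\times E')\to F(E)$, natural in $E$, such that $\operatorname{tr}\circ\operatorname{pr}_1^*$ is multiplication by $\deg E'$.
\end{enumerate}
Axiom (T2) is implied by $\Aff^1$-invariance. With this weaker axiom, $\Br$ is a transfer functor in every characteristic, because $\Br\PP^1_L=\Br L$ and corestriction provides (T3).

\subsection{The obstruction applied to \'etale covers}
Let $X(\Ad)^\ho$ be the intersection of the sets $X(\Ad)^F$ over all descent functors and all transfer functors. Define
\[
 X(\Ad)^{\et,\ho}:=\bigcap_{G,\ g\colon Y\to X}\ \ \bigcup_{[\sigma]\in H^1(k,G)}g^\sigma\bigl(Y^\sigma(\Ad)^\ho\bigr),
\]
where $G$ runs over finite \'etale $k$-group schemes, $g$ runs over $G$-torsors, and $g^\sigma\colon Y^\sigma\to X$ is the twist of $g$ by the cocycle $\sigma$. The same formula with $\Br$ in place of $\ho$ defines $V(\Ad)^{\et,\Br}$ for any projective $k$-scheme $V$. Each $k$-point lifts to some twist, the trivial group is allowed, and $\Br$ is a transfer functor. These facts give the inclusions displayed before Theorem~\ref{T:main}.

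\subsection{Comparisons}

\begin{proof}[Proof of Theorem~\ref{T:strength}(a)]
A nonconstant map $\Aff^1\to B$ over an extension field would specialize to one over $\kbar$, so there is none. Hence $B(U)=B(U\times\Aff^1)$ for $U\in\Reg$, and $\Hom(-,B)$ is a descent functor. Given $x=(x_v)\in X(\Ad)^\ho$, there is therefore a point $b\in B(k)$ with $x\in X_b(\Ad)$.

Suppose that $x\notin X_b(\Ad)^{\et,\Br}$. Then there is a torsor $Y\to X_b$ under a finite \'etale group scheme $G$ such that $x$ lifts to no $Y^\sigma(\Ad)^{\Br}$. The classes $[\sigma]$ for which $x$ lifts to $Y^\sigma(\Ad)$ are those that localize to $[Y_{x_v}]$ at every $v$. They are finite in number \cite[III.4.6]{Ser97}; let $S$ be a set of representing cocycles. For $\sigma\in S$, the set $\Lambda_\sigma\subseteq Y^\sigma(\Ad)$ of lifts of $x$ is a product of finite sets, and pairing with a given Brauer class depends on finitely many coordinates. By compactness there are finitely many pairs $(\sigma_i,A_i)$, with $\sigma_i\in S$ and $A_i\in\Br Y^{\sigma_i}$, such that for each $\sigma\in S$
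\begin{equation}\label{E:no lift}
 \text{no point of $\Lambda_\sigma$ is orthogonal to all the $A_i$ with $\sigma_i=\sigma$.}
\end{equation}
For a suitable $n$, each $A_i$ is represented by a $\mu_n$-gerbe $\alpha_i$.

For $U\in\Reg$, let $\calF(U)$ be the $2$-groupoid of the following data: a morphism $c\colon U\to B$, a $G$-torsor $T$ over the scheme $c^{-1}(b)$, and for each $i$ a $\mu_n$-gerbe on $T^{\sigma_i}$. All these data satisfy \'etale descent. A morphism $U\times\Aff^1\to B$ comes from a unique $c\colon U\to B$, and its fiber above $b$ is $c^{-1}(b)\times\Aff^1$. In characteristic $0$, taking the product with $\Aff^1$ changes neither the groupoid of $G$-torsors nor the cohomology of $\mu_n$ \cite[XV, \S2]{SGA4}. Thus $\pi_0\calF$ is a descent functor.

Apply the definition of $X(\Ad)^{\pi_0\calF}$ to $(\beta,Y,(\alpha_i))$. We obtain a $G$-torsor $T$ over $k$, classes $a_i\in H^2(T^{\sigma_i},\mu_n)$, and isomorphisms $\psi_v\colon T_{k_v}\to Y_{x_v}$ whose twists pull $\alpha_i$ back to $a_i$. The class of $T$ is that of some $\sigma\in S$, so $T^\sigma$ has a $k$-point $t$. Then $(\psi_v^\sigma(t))_v\in\Lambda_\sigma$. When $\sigma_i=\sigma$, the values of $A_i$ at this adelic point come from the single class $a_i(t)\in H^2(k,\mu_n)$, so their invariants add up to $0$. This contradicts~\eqref{E:no lift}. For the last assertion, take $B=\Spec k$.
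\end{proof}

Over a number field, it follows that $X(\Ad)^\ho=\emptyset$ for the $3$-fold of \cite{Poo10}: its base has positive genus, and its fibers above rational points have empty Brauer-Manin set \cite[\S1.3]{Poo10}.

\begin{remark}\label{R:sharp}
The functor $\Hom(-,X)$ satisfies (D1) and (D3). The singular complex $U\mapsto\Hom(U\times\Delta^\bullet,X)$ of \cite[\S2.3]{MV99}, where $\Delta^n\simeq\Aff^n$ is the algebraic simplex, satisfies (D1) and (D2). In both cases $F(X)$ is nonempty, while $F(k)$ is empty if $X(k)$ is. So without (D2), or without (D3), we would have $X(\Ad)^\ho=\emptyset$ whenever $X(k)=\emptyset$.
\end{remark}

\section{Curves and surfaces}\label{S:surfaces}

In this section $k$ is a number field. Let $X$ be a nice surface such that $X_\kbar$ is not uniruled. Let $R$ range over the integral curves in $X$ whose geometric components are rational. The normalization $\widetilde R$ is a smooth conic over its field of constants $k_R$. For connected $U\in\Reg$, let $\Gamma(U)$ be the bipartite graph with
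\[
 \text{vertices}\quad X(U)\ \sqcup\ \coprod_R(\Spec k_R)(U)
 \qquad\text{and edges}\quad\coprod_R\widetilde R(U),
\]
each edge joining its images in $X(U)$ and $(\Spec k_R)(U)$. Regard $\Gamma(U)$ as a space, and extend $\Gamma$ to $\Reg$ by imposing (D1).

\begin{lemma}\label{L:graph}
The functor $\Gamma$ satisfies \textup{(D2)} and \textup{(D3)}.
\end{lemma}

\begin{proof}
We may assume that $U$ is connected, hence integral. A vertex of $\Gamma(U\times\Aff^1)$ outside the subgraph $\Gamma(U)$ is a morphism $g\colon U\times\Aff^1\to X$ that is nonconstant on the generic fiber over $U$. It is not dominant, since otherwise spreading out would show that $X_\kbar$ is uniruled. So it dominates one of the curves $R$ and factors through no other. As $U\times\Aff^1$ is normal, $g$ lifts uniquely to $\widetilde R$. Thus each new vertex lies on exactly one edge, whose other end is an old vertex. Conversely, each new edge ends in a new vertex, because $\widetilde R\to X$ is finite. Hence $\Gamma(U\times\Aff^1)$ is obtained from $\Gamma(U)$ by attaching leaves. This proves (D2).

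Let $U'$ be a component of $U_L$, with stabilizer $H\subseteq\Gal(L/k)$. Then $\Gamma(U_L)^{h\Gal(L/k)}\simeq\Gamma(U')^{hH}$. Also $\Gamma(U)=\Gamma(U')^H$, since $U'\to U$ is an $H$-torsor. So (D3) reduces to the following claim: if a finite group $H$ acts on a graph $\Gamma'$ without inverting edges, then $\Gamma'^{H}\to\Gamma'^{hH}$ is an equivalence.

A graph is equivalent to its fundamental groupoid, so this is a functor between groupoids. A homotopy fixed point amounts to an $H$-stable component with a lift of the action to its universal cover. The lifted action fixes a vertex \cite[I.4.3]{Ser80}, so the functor is essentially surjective. An $H$-invariant homotopy class of paths between fixed vertices contains a unique reduced path, which must be fixed. So the functor is fully faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:strength}(b)]
Let $(x_v)\in X(\Ad)^\ho$. Curves of genus $0$ satisfy the Hasse principle, and for other curves we apply part (a) with $B=X$.

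Let $X$ be a surface that is geometrically uniruled but not geometrically rational. There is a birational morphism from $X$ to a nice conic bundle $X'\to B$, with $B$ a nice curve of positive genus \cite[III.2]{Kol96}. By (a), some fiber $X'_b$ with $b\in B(k)$ has an adelic point. Being a plane conic, it has a $k$-point. The Lang-Nishimura lemma gives $X(k)\ne\emptyset$.

For the remaining surfaces, $\pi_0\Gamma$ is a descent functor by Lemma~\ref{L:graph}. Applying it to the vertex $\operatorname{id}_X$ of $\Gamma(X)$, we find a vertex $a$ of $\Gamma(k)$ that is connected to $x_v$ in $\Gamma(k_v)$ for every $v$. If $a\in X(k)$, we are done. Otherwise $a$ corresponds to a curve $R$ with $k_R=k$. This vertex is not isolated in $\Gamma(k_v)$, so $\widetilde R(k_v)\ne\emptyset$ for every $v$. The conic $\widetilde R$ then has a $k$-point, and so does $X$.
\end{proof}

\section{A union of planes}\label{S:planes}

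From here on, $k$ is an arbitrary global field and $d\ge1$ is fixed.

\begin{lemma}\label{L:polynomial}
There is a separable polynomial $f\in k[x]$ such that
\begin{enumerate}
\item[(i)] each irreducible factor of $f$ has degree greater than $d$;
\item[(ii)] $f$ has a root in every $k_v$;
\item[(iii)] the Galois group of $f$ is a product $P\times Q$ of groups of coprime orders, and each of $P$ and $Q$ fixes some root of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose distinct primes $\ell,\ell'$ different from the characteristic. The order of $k_v^\times/k_v^{\times\ell}$ has an upper bound $N$ independent of $v$. Choose $r$ with $\ell^r>dN$. Every finite abelian group is a Galois group over $k$, so there are extensions $M$ and $M'$ with groups $P=(\Z/\ell)^r$ and $Q=(\Z/\ell')^r$. Put
\[
 Z:=\Spec M'\ \sqcup\coprod_{H\subseteq P,\ (P:H)>d}\Spec M^H.
\]
Since $k$ is infinite, $Z\simeq\Spec k[x]/(f)$ for a separable $f$. Properties (i) and (iii) are clear. By local class field theory, the decomposition group $H\subseteq P$ of a place $v$ has order at most $N$, hence index greater than $d$. The field $M^H$ embeds in $k_v$, which gives (ii).
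\end{proof}

Fix such an $f$. Let $L$ be its splitting field, $G=P\times Q$ its Galois group, and $V\subset L$ its set of roots. Put
\[
 Z:=\Spec k[x]/(f),\qquad \Sigma:=\{f(x_1)f(x_2)f(x_3)=0\}\subset\Aff^3,
\]
and define $\iota\colon Z\to\Sigma$ by $\theta\mapsto(\theta,0,0)$. Over $L$, the scheme $\Sigma$ is the union of the planes $x_i=\theta$ with $\theta\in V$. The nerve of this family of planes is the join $K:=V*V*V$.

\begin{proposition}\label{P:constant}
Let $Y$ be a smooth projective $k$-scheme and let $j\colon\Sigma\to Y$ be a morphism. Let $F$ be a descent functor or a transfer functor. For every $A\in F(Y)$, the element $(j\iota)^*A\in F(Z)$ comes from $F(k)$.
\end{proposition}

\begin{proof}
{\em Descent functors:} Write $F=\pi_0\calF$. For nonempty $I\subseteq\{1,2,3\}$, let $\Sigma_I\subseteq\Sigma$ be defined by $f(x_i)=0$ for $i\in I$. Thus $\Sigma_I=Z^I\times\Aff^{3-\#I}$ belongs to $\Reg$. For $I\subseteq J$, the inclusion $\Sigma_J\to\Sigma_I$ lies above the projection $Z^J\to Z^I$. We get maps
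\[
 \calF(Y)\longrightarrow\lim_I\calF(\Sigma_I)\overset{\sim}{\longleftarrow}\lim_I\calF(Z^I),
\]
the second being an equivalence by (D2). Since $\iota$ is a section of $\Sigma_{\{1\}}\to Z$, the map $(j\iota)^*$ factors up to homotopy through the projection
\begin{equation}\label{E:projection}
 \lim_I\calF(Z^I)\longrightarrow\calF(Z^{\{1\}})=\calF(Z).
\end{equation}

Let $T$ be the $G$-space $\calF(L)$. For finite \'etale $k$-schemes $E$ split by $L$, axioms (D3) and (D1) give equivalences
\[
 \calF(E)\simeq\calF(E_L)^{hG}\simeq\Map(E(L),T)^{hG},
\]
natural in $E$. The colimit of the $G$-spaces $V^I$ is the join $K$. So \eqref{E:projection} is the map
\[
 \Map(K,T)^{hG}\longrightarrow\Map(V,T)^{hG}
\]
given by restriction to the first copy of $V$. By Lemma~\ref{L:null}, the inclusion $V\to K$ is homotopic, as a map of $G$-spaces, to one that factors through a point. Hence \eqref{E:projection} factors up to homotopy through $T^{hG}\to\Map(V,T)^{hG}$, which is the pullback $\calF(k)\to\calF(Z)$.

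{\em Transfer functors:} Put $a:=(j\iota)^*A$. A component of $Z\times Z$ is the spectrum of a field containing two roots $\theta,\theta'$. Over that field, consecutive members of the sequence
\[
 (\theta,0,0),\quad(\theta,\theta,0),\quad(\theta',\theta,0),\quad(\theta',0,0)
\]
lie on a line contained in $\Sigma$. The restriction of $j$ to such a line extends to $\PP^1$, because $Y$ is projective. So (T1) and (T2) give $\operatorname{pr}_1^*a=\operatorname{pr}_2^*a$ in $F(Z\times Z)$.

Restrict this equality to $Z\times E'$, where $E'$ is a component of $Z$, and apply $\operatorname{tr}$. By (T3), $(\deg E')\,a$ is the pullback of $\operatorname{tr}(a|_{E'})\in F(k)$. By Lemma~\ref{L:polynomial}(iii), one component has degree dividing $\#P$ and one has degree dividing $\#Q$. These degrees are coprime, so $a$ comes from $F(k)$.
\end{proof}

\section{A pencil containing the planes}\label{S:pencil}

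\begin{lemma}\label{L:pencil}
There is a nice $3$-fold $W$ containing $\Aff^3$ as an open subscheme such that
\begin{enumerate}
\item[(i)] $\phi:=f(x_1)f(x_2)f(x_3)$ extends to a morphism $W\to\PP^1$;
\item[(ii)] $\phi$ is smooth above the complement of a finite closed subset of $\PP^1$;
\item[(iii)] the fiber $\Sigma':=\phi^{-1}(0)$ has no closed point of degree at most $d$;
\item[(iv)] $\Sigma'_\kbar$ is connected, and all its finite \'etale covers are trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $W_0:=(\PP^1)^3$, consider the divisors $D_i=\{f(x_i)=0\}$ and $E_i=\{x_i=\infty\}$, which we call boundary divisors. They need not be connected, but they and all their intersections are smooth over $k$ of the expected dimension, or empty. This property persists if we blow up the intersection of two boundary divisors, take strict transforms, and add the exceptional divisor to the boundary. We keep the names $D_i$ for strict transforms. On $W_0$,
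\[
 \operatorname{div}\phi=D_1+D_2+D_3-(\deg f)(E_1+E_2+E_3).
\]

If $D_1$ meets a boundary divisor $E$ along which $\phi$ has order $-m<0$, blow up $D_1\cap E$. This separates $D_1$ from $E$, and $\phi$ has order $1-m\le0$ along the exceptional divisor. The sum of the pole orders of the boundary divisors meeting $D_1$ therefore drops. After finitely many steps, $D_1$ misses the polar divisor. Do the same for $D_2$ and then for $D_3$. The centers lie in the polar divisor, so they avoid $\Aff^3$ and the $D_i$ already treated. On the resulting variety $W$ the zeros and poles of $\phi$ are disjoint, so $\phi$ is a morphism. Moreover $\Sigma'=D_1+D_2+D_3$, and the other boundary divisors make up $W-\Aff^3$.

(ii) At a critical point in $\Aff^3$ with $\phi\ne0$, we have $f'(x_i)=0$ for all $i$. There are finitely many such points, since $f'\ne0$. Now let $w\in W-\Aff^3$ satisfy $\phi(w)\ne0,\infty$. Then $w$ lies on an exceptional divisor, so its image $w_0\in W_0$ lies on some $D_i$. The form $d\phi/\phi$ has residue $1$ along $D_i$. Hence it does not vanish at $w_0$ as a section of the bundle of $1$-forms with logarithmic poles along the boundary. Each blow-up is given in local coordinates by $(s,t,u)\mapsto(s,st,u)$, so this bundle pulls back to the corresponding bundle on $W$. Thus $d\phi/\phi$ is nonzero at $w$ as a logarithmic form. Since it is regular at $w$, it is also nonzero there as an ordinary form. So $\phi$ is smooth at $w$.

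(iii) Each $D_i$ maps to $Z$; use Lemma~\ref{L:polynomial}(i).

(iv) Work over $\kbar$. By transversality, no component of an intersection of some of the $D_i$ lies in another boundary divisor. So the components $S_a$ of $\Sigma'$ are the closures of the planes of $\Sigma$, each nonempty double intersection is the closure of a line, and each nonempty triple intersection is one point. The nerve is again $K$. It is connected and simply connected, being a join of three nonempty sets. In particular $\Sigma'$ is connected.

Each $S_a$ is a smooth projective rational surface, so it is simply connected \cite[XI, \S1]{SGA1}. Given a finite \'etale cover of $\Sigma'$ of degree $n$, consider its set of $n$ sections over each $S_a$. These sets are matched along the double curves, compatibly at the triple points, so they form a local system on $K$. This local system is trivial. The sections therefore assemble into a partition of the cover into $n$ closed subsets, each of degree $1$ over $\Sigma'$.
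\end{proof}

\section{Construction}\label{S:construction}

\begin{lemma}\label{L:curve}
There is a nice curve $C$ over $k$ with $C(k)\ne\emptyset$ whose closed points of degree at most $d$ are finite in number and have separable residue fields.
\end{lemma}

\begin{proof}
If $k$ is a number field, put $m:=1$. Otherwise write $k$ as an extension of $\F_p(t)$ of finite degree $m$. Let $C$ be the Fermat curve $x^n+y^n=z^n$, with $n\ge2dm+2$ invertible in $k$. It contains $(1:0:1)$. Over an algebraically closed field, an effective divisor on $C$ of degree at most $n-2$ imposes independent conditions on forms of degree $n-3$, so by Riemann-Roch it does not move in a linear system.

Over a number field, Frey \cite[Proposition~2]{Fre94} deduced from Faltings' theorem on subvarieties of abelian varieties that a nice curve with a rational point and infinitely many points of degree at most $d$ has a nonconstant map to $\PP^1$ of degree at most $2d$. Our curve has no such map.

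In characteristic $p$, let $C_0$ be the same curve over $\F_p$. Let $k'$ be the residue field of a closed point of $C$ of degree at most $d$, so $[k':\F_p(t)]\le dm$. Suppose that $\Spec k'\to C_0$ is dominant. The smooth projective curve with function field $k'$ then maps onto $C_0$, and maps to $\PP^1$ with degree at most $dm$. Pushing forward the geometric fibers of the second map gives a moving family of linearly equivalent divisors of degree at most $dm$ on $C_0$, which is impossible. So our point lies above a closed point of $C_0$ of degree at most $dm$. These closed points form a finite \'etale $\F_p$-scheme, and the lemma follows.
\end{proof}

Let $\Pi\subset C$ be the finite \'etale subscheme formed by the points of degree at most $d$. Let $\Theta\subset\PP^1$ be a finite closed subset containing $0$ and $\infty$, outside which $\phi$ is smooth.

We need a finite morphism $\gamma\colon C\to\PP^1$ that is \'etale above $\Theta$ and sends $\Pi$ to $0$. Choose a line sheaf $\LL$ such that $\LL$ and $\LL(-\Pi)$ are very ample, and consider pairs $(s,s')\in H^0(\LL(-\Pi))\times H^0(\LL)$ over an algebraic closure. By Bertini's theorem, a general $s$ has only simple zeros as a section of $\LL$. The same holds for $s'$, and for $s-bs'$ at each geometric point $b\ne0,\infty$ of $\Theta$, since each of these is a general section of $\LL$. Also, general $s$ and $s'$ have no common zero. As $k$ is infinite, such a pair exists over $k$. Put $\gamma:=s/s'$ and
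\[
 X:=W\times_{\PP^1}C.
\]
Fix $c_0\in C(k)$. The fiber of $X\to C$ above $c_0$ is $\Sigma'$, so we have an embedding $j\colon\Sigma'\to X$.

\begin{proposition}\label{P:X}
The scheme $X$ is a nice $3$-fold with no closed point of degree at most $d$.
\end{proposition}

\begin{proof}
At points above $\Theta$ the map $X\to W$ is \'etale, and at all other points $X\to C$ is smooth. So $X$ is smooth and projective of dimension $3$. Since $\phi$ is flat, so is $X\to C$. Every connected component of $X_\kbar$ thus surjects onto $C_\kbar$ and meets the connected fiber $\Sigma'_\kbar$. Hence $X$ is nice.

A closed point of degree at most $d$ would map into $\Pi$, hence to $0\in\PP^1$. Its image in $W$ would then contradict Lemma~\ref{L:pencil}(iii).
\end{proof}

\section{No homotopy-invariant obstruction, even on \'etale covers}\label{S:no obstruction}

Together with Proposition~\ref{P:X}, the following result proves Theorem~\ref{T:main}.

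\begin{theorem}\label{T:no obstruction}
The set $X(\Ad)^{\et,\ho}$ contains the nonempty set $j\iota(Z(\Ad))$.
\end{theorem}

\begin{proof}
The set $Z(\Ad)$ is nonempty by Lemma~\ref{L:polynomial}(ii). Let $(z_v)\in Z(\Ad)$, and let $g\colon Y\to X$ be a torsor under a finite \'etale $k$-group scheme. By Lemma~\ref{L:pencil}(iv) and the homotopy exact sequence \cite[IX.6.1]{SGA1}, the map $\pi_1(\Sigma')\to\Gal(\kbar/k)$ is an isomorphism. So $j^*Y$ is the pullback of a torsor over $k$, given by a cocycle $\sigma$. Then $j^*Y^\sigma$ has a section; that is, $j=g^\sigma\circ j'$ for a morphism $j'\colon\Sigma'\to Y^\sigma$.

Put $y_v:=j'\iota(z_v)$. Let $F$ be a descent functor or a transfer functor, and let $A\in F(Y^\sigma)$. By Proposition~\ref{P:constant} applied to $j'|_\Sigma$, the element $(j'\iota)^*A\in F(Z)$ comes from some $a\in F(k)$. Pulling back along $z_v$ shows that $y_v^*A$ is the image of $a$ for every $v$. Thus $(y_v)\in Y^\sigma(\Ad)^\ho$, and $g^\sigma$ maps this point to $(j\iota(z_v))$.
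\end{proof}

\begin{remark}
Properties (ii) and (iii) of Lemma~\ref{L:polynomial} survive any finite extension $k'/k$, since a subgroup of $P\times Q$ is the product of its intersections with $P$ and $Q$. So Theorem~\ref{T:no obstruction} holds for $X_{k'}$ as well. The single variety $X$ is therefore a counterexample over all extensions of $k$ of degree at most $d$ at once. The same proof applies to $X\times\PP^n$, giving examples in every dimension at least $3$.
\end{remark}

\appendix
\section{Homotopy fixed points}

Here ``simply connected'' includes nonempty and connected. We use two standard facts.
\begin{enumerate}
\item[(a)] For $m\ge1$ there is a functor $T\mapsto T[1/m]$ on simply connected spaces, with a natural map $T\to T[1/m]$ identifying $\pi_i(T[1/m])$ with $\pi_i(T)\otimes\Z[1/m]$ \cite[Chapter~V]{BK72}.
\item[(b)] If a finite group $H$ acts on a simply connected space $T$ whose homotopy groups are $\Z[1/\#H]$-modules, then $T^{hH}$ is simply connected.
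\end{enumerate}
To see (b), view $T^{hH}$ as the space of sections of a fibration over $BH$ with fiber $T$. For $r\in\{-1,0,1\}$, the obstructions to extending a map $S^r\to T^{hH}$ over the disc lie in the groups $H^{i-r}(H,\pi_iT)$ with $i\ge2$. These vanish because $i-r\ge1$.

\begin{lemma}\label{L:null}
Let $G=P\times Q$, where $P$ and $Q$ are finite groups of coprime orders. Let $V$ be a finite $G$-set with $V^P\ne\emptyset$ and $V^Q\ne\emptyset$, and let $K=V*V*V$. Then the inclusion $V\to K$ of the first factor lies in the image of $\pi_0(K^{hG})\to\pi_0\bigl(\Map(V,K)^{hG}\bigr)$.
\end{lemma}

\begin{proof}
For a subgroup $H\subseteq G$, the fixed subcomplex $K^H$ is $V^H*V^H*V^H$. It is simply connected whenever $V^H\ne\emptyset$. Given a $G$-space $T$ with a map from $V$, let $N(T)$ be the homotopy fiber, above that map, of
\[
 T^{hG}\longrightarrow\Map(V,T)^{hG}\simeq\prod_{\theta}T^{hG_\theta}.
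\]
Here $\theta$ runs over representatives of the orbits in $V$, and $G_\theta$ is its stabilizer. We must show that $N(K)\ne\emptyset$.

Put $m:=\#P$ and $n:=\#Q$. For every abelian group $M$, the sequence
\[
 0\to M\to M[1/m]\oplus M[1/n]\to M[1/mn]\to0
\]
is exact. By (a) and the Mayer-Vietoris sequence of homotopy groups, the $G$-space $K$ is the fiber product of $K[1/m]$ and $K[1/n]$ over $K[1/mn]$. Since $N$ commutes with limits,
\[
 N(K)\simeq N(K[1/m])\times_{N(K[1/mn])}N(K[1/n]).
\]
By (b), $N(K[1/mn])$ is a homotopy fiber of a map between simply connected spaces, so it is connected. It therefore suffices to show that the other two spaces are nonempty. By symmetry we need only treat $N(K[1/m])$.

The group $G$ acts on the simply connected space $K^Q$ through $P$. By (b), there is a point $a_0\in(K^Q[1/m])^{hP}$. Inflating to $G$ and using $K^Q\subseteq K$, we obtain $a\in K[1/m]^{hG}$.

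Let $\theta\in V$. Since $m$ and $n$ are coprime, $G_\theta=P'\times Q'$ with $P'\subseteq P$ and $Q'\subseteq Q$. The simply connected space $K^{Q'}$ contains both $K^Q$ and the vertex $\theta$, and $G_\theta$ acts on it through $P'$. So the restriction of $a$ to $G_\theta$ and the fixed point $\theta$ both lie in the image of
\[
 (K^{Q'}[1/m])^{hP'}\longrightarrow K[1/m]^{hG_\theta}.
\]
The source is connected by (b), so they are joined by a path. The point $a$, together with one such path for each orbit, is a point of $N(K[1/m])$.
\end{proof}

\end{document}
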